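\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[bookmarks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}

\begin{document}
\title[A Sharp Mass--Systole Inequality]{A Sharp Mass--Systole Inequality for Black Strings and Black Branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an optimal inequality of Penrose type for manifolds with nonnegative scalar curvature that are asymptotic to $\bR^3\times T^k$, where $1\le k\le 4$. It bounds the mass from below in terms of the two-dimensional systole. It requires no symmetry, no connectedness of the horizon, and no relation between the mass and the size of the torus. The best constant is explicit and is not given by the uniform black string. The proof combines weighted minimal slicing with a Dirac operator whose magnetic field solves a nonlinear flow problem.
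\end{abstract}

\maketitle

\section{Introduction}
This article concerns the Penrose inequality in the presence of compact extra dimensions. We determine the least possible mass of a black string or black brane whose two-dimensional cross-sections all have at least a given area.

Let $T^k$ be a flat torus and let $g_0$ be the product metric on $\bR^3\times T^k$. We say that $(M^{3+k},g)$ is \emph{asymptotic to $\bR^3\times T^k$} if the complement of a compact set is diffeomorphic to $(\bR^3\setminus B)\times T^k$, the scalar curvature $R_g$ is integrable, and $g-g_0=O_2(r^{-\tau})$ for some $\tau>\frac12$. Here $r=|x|$ for $x\in\bR^3$, and $O_l(r^{-a})$ means that the derivatives of order $i\le l$ are $O(r^{-a-i})$. The mass per unit volume of the torus is
\[
m=\frac{1}{16\pi|T^k|}\lim_{\rho\to\infty}\int_{\{r=\rho\}}(\dv_{g_0}g-d\tr_{g_0}g)(\p_r).
\]
We write $\eta$ for the outward unit normal of a boundary and $H$ for its mean curvature, which is positive for a Euclidean ball. Throughout the paper,
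\begin{equation}\label{eqn:constants}
\mu=\frac{k+1}{k+2},\qquad c=\sqrt{2\mu},\qquad q_0=\frac{(c-1)^{c-1}}{(c+1)^{c+1}},\qquad C_k=\frac{2\sqrt{q_0}}{c}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $1\le k\le4$, and let $(M^{3+k},g)$ be a connected, orientable manifold with compact boundary that is asymptotic to $\bR^3\times T^k$. Assume that the projection of the end to $T^k$ extends continuously to $M$. Let $\Omega$ be a closed two-form on $M$ with nonzero integral over the large spheres $S^2\times\{\mathrm{pt}\}$, and put
\[
\sA(M,g):=\inf\Big\{|\Sigma|:\Sigma\subset M\text{ is a closed oriented surface, }\int_\Sigma\Omega\ne0\Big\}.
\]
If $R_g\ge0$ in $M$ and $H\ge0$ on $\p M$, then
\[
m\ge C_k\sqrt{\frac{\sA(M,g)}{16\pi}}.
\]
The constant $C_k$ is optimal, even among scalar-flat metrics on $[0,\infty)\times S^2\times T^k$ with totally geodesic boundary.
\end{theorem}

The values of $C_1,\dots,C_4$ are approximately $0.656$, $0.567$, $0.525$ and $0.501$.

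For asymptotically flat three-manifolds, the Riemannian Penrose inequality is due to Huisken--Ilmanen \cite{HI} and Bray \cite{Bray}; for all dimensions, see Bi--Zhu \cite{BZ}. For ends with a compact fiber, positive mass theorems were proved by Dai \cite{Dai}, Minerbe \cite{Minerbe}, and Chen--Liu--Shi--Zhu \cite{CLSZ}. A topological assumption on the torus is needed, since the mass can be negative when a circle at infinity is contractible (see \cite{CLSZ}).

To our knowledge, the problem of strengthening these theorems to a sharp inequality of Penrose type, without symmetry, has remained open. The obvious candidate compares the volume of the horizon with that of the uniform black brane, which is the product of a Schwarzschild manifold with $T^k$. That candidate is false for large tori, because of the Gregory--Laflamme instability \cite{GLaf}; see Figueras--Murata--Reall \cite{FMR}. We follow instead Zhu's proposal \cite{Zhu-Penrose} to regard the Penrose inequality as a systolic inequality. For $k=1$, Theorem \ref{thm:main} bounds $|T^1|\sqrt{\sA}$ by a multiple of the total mass $|T^1|\,m$, in the spirit of the hyperhoop conjecture of Ida and Nakao \cite{IN}.

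The uniform black brane has $m=\sqrt{\sA/16\pi}$, so it is not extremal. The metrics that approach equality in Section \ref{sec:sharp} converge to the product of $S^2$ with a hyperbolic cusp, glued to the exterior of a static soliton of Gross--Perry type \cite{GP}.

We deduce Theorem \ref{thm:main} from a statement in dimension three. For a function $\psi$ on a Riemannian manifold and $k\in[1,\infty]$, let
\[
S_k(g,\psi):=R_g-2\Delta\psi-\Big(1+\frac1k\Big)|\nabla\psi|^2 .
\]
For integer $k$, this is the scalar curvature of $g+e^{2\psi/k}g_{T^k}$. For $k=\infty$, it is Perelman's weighted scalar curvature, which underlies Gromov's $T^\rtimes$-stabilized scalar curvature \cite{Gromov}. In that case we put $\mu=1$ in \eqref{eqn:constants}.

\begin{theorem}\label{thm:weighted}
Let $k\in[1,\infty]$. Let $(P^3,g)$ be a complete, connected, orientable manifold with compact boundary and one end, and let $\psi\in C^\infty(P)$. Assume that the end is diffeomorphic to $\bR^3\setminus B$, with
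\[
g=\Big(1+\frac\alpha r\Big)g_{\bR^3}+O_\infty(r^{-3/2}),\qquad \psi=\frac\beta r+O_\infty(r^{-3/2}).
\]
Let $\Omega$ be a closed two-form with nonzero integral over the large spheres, and define $\sA(P,g)$ as above. If $S_k(g,\psi)\ge0$ in $P$ and $H+\p_\eta\psi\ge0$ on $\p P$, then
\[
\frac{\alpha+\beta}{2}\ge C_k\sqrt{\frac{\sA(P,g)}{16\pi}}.
\]
\end{theorem}

The left side is, up to normalization, the weighted mass of Baldauf and Ozuch \cite{BO}. McCormick \cite{McC} bounded it in terms of the weighted area $\int e^\psi$ of a horizon, by a conformal reduction to the classical inequality. Since $e^\psi$ can be arbitrarily small on the horizon, that bound does not control the unweighted area in Theorem \ref{thm:weighted}.

To prove Theorem \ref{thm:weighted}, we convert the lower bound on areas into a bounded divergence-free vector field. We then deform this field so that it becomes the gradient of a harmonic function wherever its potential exceeds a threshold. The equation that does this is a regularized form of the dam problem \cite{BKS}. The deformed field is the curvature of a line bundle, and a small mass would contradict an index theorem for the twisted Dirac operator. Dirac operators with potentials on bands were developed by Cecchini--Zeidler \cite{CZ} and, for spectral curvature bounds, by Hirsch--Kazaras--Khuri--Zhang \cite{HKKZ}. Liu \cite{Liu} recently proved a band inequality that retains the pointwise curvature of a twisting line bundle. Proposition \ref{prop:band} is a statement of this type with an additional drift field.

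\begin{remark}
The bound $k\le4$ is used only for the regularity of minimal hypersurfaces. We do not prove a rigidity statement. We also do not address the different question of an optimal bound for the $(k+2)$-dimensional volume of the horizon.
\end{remark}

Section \ref{sec:band} contains the Dirac operator argument, and Section \ref{sec:flux} constructs the bounded vector field. We prove Theorem \ref{thm:weighted} in Section \ref{sec:weighted}. The inequality of Theorem \ref{thm:main} is proved in Section \ref{sec:slicing}, and its optimality in Section \ref{sec:sharp}. Appendix \ref{sec:asymptotics} records an asymptotic expansion needed for the slicing.

\section{A Band Inequality with Magnetic Flux}\label{sec:band}
In this section, we prove the obstruction on which the paper rests. For a Lipschitz function $h$ and a Lipschitz vector field $Z$, define
\[
Q(h,Z):=(2-\mu)h^2-2\dv Z-\mu|Z|^2-2|\nabla h-\mu hZ| .
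\]

\begin{proposition}\label{prop:band}
Let $(V^3,g)$ be compact, connected and oriented, with $\p V=\p_-V\sqcup\p_+V$, and suppose $S_k(g,\psi)\ge0$. Let $X$ be a smooth divergence-free vector field. Assume that its flux through each closed oriented surface lies in $4\pi\bZ$, and that its flux through $\p_+V$ is nonzero. Then there are no Lipschitz $h$ and $Z$ with all of the following properties:
\begin{enumerate}[(i)]
\item $Q(h,Z)\ge2|X|$ almost everywhere in $V$.
\item $H+\p_\eta\psi+\la Z,\eta\rg+h\ge0$ on $\p_-V$.
\item $H+\p_\eta\psi+\la Z,\eta\rg-h>0$ on $\p_+V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $h$ and $Z$ exist. There is a Hermitian line bundle $L$ with a connection of curvature $-\frac i2*X^\flat$. Choose a spin structure and twist the spinor bundle by $L$. Let $\gamma(v)$ be $i$ times Clifford multiplication by $v$. Then $\gamma(v)$ is Hermitian and, for a suitable orientation,
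\[
\gamma(v)\gamma(v')=\la v,v'\rg+i\gamma(v\times v').
\]
Put $\mathcal D=\sum_j\gamma(e_j)\nabla_{e_j}$, and impose the boundary conditions $\gamma(\eta)\sigma=\pm\sigma$ on $\p_\pm V$. By \cite[Theorem B]{Freed}, the index of this elliptic problem equals, up to a fixed sign, the index of the twisted Dirac operator of $\p_+V$. The latter is $\deg L|_{\p_+V}\ne0$. Replacing $L$ by its dual if necessary, we may assume that the index is positive. Terms of order zero do not change the index, so there is $\sigma\not\equiv0$ satisfying the boundary conditions and
\[
2\mathcal D\sigma=(2-\mu)h\,\sigma-\mu\gamma(Z)\sigma .
\]

Let $\phi=|\sigma|^2$, and define $J$ by $\la J,v\rg=\la\gamma(v)\sigma,\sigma\rg$. Since $\nabla\sigma=0$ almost everywhere on $\{\sigma=0\}$, it suffices to compute where $\sigma\ne0$. There $\nu=J/\phi$ is a unit vector with $\gamma(\nu)\sigma=\sigma$, and $\nu=\pm\eta$ on $\p_\pm V$. Set
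\[
\xi=\nabla\log\phi,\qquad W=(2-\mu)h\nu-\mu Z .
\]
Then $2\mathcal D\sigma=\gamma(W)\sigma$, and hence $\dv J=\phi\la W,\nu\rg$.

The spinors $\sigma$ and $i\gamma(e_j)\sigma$ form a real orthogonal basis of the fiber. Thus $2\nabla_{e_j}\sigma=\xi_j\sigma+i\gamma(Be_j)\sigma$ for a real matrix $B$. The equation for $\sigma$ gives $\xi-W=\sum_je_j\times Be_j$, so $|\xi-W|^2\le2|B|^2$. Therefore
\[
4|\nabla\sigma|^2\ge\phi\Big(|\xi|^2+\frac12|\xi-W|^2\Big).
\]
The curvature of $L$ contributes an endomorphism of norm $|X|/2$ to the Lichnerowicz formula. The boundary Dirac operator anticommutes with $\gamma(\eta)$, so it does not contribute to the integrated formula. We obtain
\[
0\ge\int_V\phi\Big(R_g-2|X|+\frac32|\xi|^2-\la W,\xi\rg-\frac12|W|^2\Big)+2\int_{\p V}H\phi .
\]
Adding the divergence identity for $2hJ-2\phi(\nabla\psi+Z)$ gives
\begin{equation}\label{eqn:integral}
0\ge\int_V\phi\,I+2\int_{\p V}\phi\big(H+\p_\eta\psi+\la Z,\eta\rg-h\la\nu,\eta\rg\big),
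\end{equation}
where
\begin{align*}
I={}&R_g-2\Delta\psi-2\la\nabla\psi,\xi\rg+\frac32|\xi|^2-\la W+2Z,\xi\rg-\frac12|W|^2\\
&-2\dv Z+2\la\nabla h+hW,\nu\rg-2|X| .
\end{align*}
Since $S_k\ge0$ and $(1+\frac1k)^{-1}=2-\frac1\mu$, the first three terms of $I$ sum to at least $-(2-\frac1\mu)|\xi|^2$. Moreover, $W+2Z=(2-\mu)(h\nu+Z)$. Hence the first line of $I$ is at least
\begin{align*}
&\frac{2-\mu}{2\mu}|\xi|^2-(2-\mu)\la h\nu+Z,\xi\rg-\frac12|W|^2\\
&\quad\ge-\frac{\mu(2-\mu)}2|h\nu+Z|^2-\frac12|W|^2=-(2-\mu)h^2-\mu|Z|^2 .
\end{align*}
It follows that
\[
I\ge(2-\mu)h^2-\mu|Z|^2-2\dv Z+2\la\nabla h-\mu hZ,\nu\rg-2|X|\ge0 .
\]
Now \eqref{eqn:integral}, (ii) and (iii) force $\sigma=0$ on $\p_+V$. Extend $\sigma$ by zero to a collar beyond $\p_+V$. The extension satisfies $|\mathcal D\sigma|\le C|\sigma|$, so it vanishes identically by unique continuation (see \cite[Chapter 8]{BW}). This is a contradiction.
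\end{proof}

\section{Construction of a Bounded Flux}\label{sec:flux}
In this section, $(P,g,\psi)$ is as in Theorem \ref{thm:weighted}. We write $\sA=\sA(P,g)$, which is positive because closed surfaces of small area are null-homologous. Let $P_\rho$ be the compact part of $P$ cut off by the sphere $\{r=\rho\}$. Stokes' theorem shows that $\p P\ne\emptyset$.

\begin{lemma}\label{lem:cut}
It suffices to prove Theorem \ref{thm:weighted} when $H_2(P;\bZ)$ is generated by the components of $\p P$.
\end{lemma}

\begin{proof}
For large $\rho$, the boundary of $P_\rho$ is weakly mean convex in the metric $e^\psi g$. Suppose that some class in $H_2(P_\rho)$ has nonzero image in $H_2(P_\rho,\p P_\rho)$, and minimize the $e^\psi g$-area in this class. The minimizer is smooth, and each of its components is either a boundary component or disjoint from the boundary. Some interior component is nonzero in relative homology, so it does not separate $P$.

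Cut $P$ along this component. The result is connected and has the same end. The two new boundary components satisfy $H+\p_\eta\psi=0$, and $\sA$ does not decrease. A family of disjoint closed oriented surfaces with connected complement has at most $b_1(P)$ members, so the process stops. At that point $H_2(\p P_\rho)\to H_2(P_\rho)$ is onto, and the outer sphere is homologous to the sum of the other boundary components.
\end{proof}

We make this assumption from now on. Let $\Sigma_1,\dots,\Sigma_l$ be the components of $\p P$, oriented by the inward normal $n=-\eta$. For $I\subset\{1,\dots,l\}$, consider the compact smooth domains $U\subset P$ that contain a neighborhood of $\Sigma_i$ for $i\in I$ and are disjoint from the remaining components. Let $a(I)$ be the infimum of $|\p U\setminus\p P|$ over these domains.

\begin{lemma}\label{lem:index}
After relabeling, $a(I)\ge\sA$ whenever $1\in I$.
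\end{lemma}

\begin{proof}
Call $I$ small if $a(I)<\sA$. For such a set, $\sum_{i\in I}\int_{\Sigma_i}\Omega=0$. Taking differences of domains with transverse boundaries and rounding the corners, we obtain
\[
a(I\setminus I')+a(I'\setminus I)\le a(I)+a(I').
\]
Suppose that the small sets cover $\{1,\dots,l\}$, and choose a cover by small sets for which the sum of the cardinalities is least. If two members $I$ and $I'$ overlap, then one of $I\setminus I'$ and $I'\setminus I$ is small. Substituting it for $I$ or $I'$, respectively, lowers the sum. Hence the cover is a partition, and $\int_{\p P}\Omega=0$. This contradicts the assumption on $\Omega$.
\end{proof}

The next statement is a form of the duality between flows and cuts; compare \cite{Federer-real}.

\begin{proposition}\label{prop:flux}
For each $q_1>4\pi/\sA$, there is a smooth divergence-free vector field $X_0$ on $P$ such that $|X_0|\le q_1$, $|X_0|=O(r^{-2})$, and
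\[
\int_{\Sigma_j}\la X_0,n\rg=4\pi\delta_{1j},\qquad j=1,\dots,l.
\]
\end{proposition}

\begin{proof}
Let $u\in C^\infty(P_\rho)$ be constant on each $\Sigma_j$ and zero on $\{r=\rho\}$. The coarea formula and Lemma \ref{lem:index} give $\int|\nabla u|\ge\sA\,|u(\Sigma_1)|$. By the Hahn--Banach theorem, there is a measurable field $Y$ with $|Y|\le4\pi/\sA$ such that $\int\la Y,\nabla u\rg=-4\pi u(\Sigma_1)$ for all these $u$. Thus $*Y^\flat$ is a weakly closed two-form with the required periods.

Regularize this form in the interior by de Rham's method. Then pull it back by an embedding of $P_\rho$ into its interior that is $C^1$-close to the identity. We obtain a smooth closed form on $P_\rho$ with the same periods, and its supremum norm is larger by an arbitrarily small amount.

Finally, pull this form back to $P$ by a radial map $r\mapsto\vartheta(r)$, where $0\le\vartheta'\le1$, $\vartheta(r)=r$ for $r\le\rho-1$, and $\vartheta$ is constant for $r\ge\rho$. The Lipschitz constant of this map tends to $1$ as $\rho\to\infty$, and the pullback is $O(r^{-2})$. For large $\rho$, the dual vector field has the required properties.
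\end{proof}

\section{Proof of Theorem \ref{thm:weighted}}\label{sec:weighted}
By scaling, it is enough to derive a contradiction from
\begin{equation}\label{eqn:contrary}
\sA>\frac{4\pi}{q_0}\qquad\text{and}\qquad\alpha+\beta<\frac2c .
\end{equation}
Fix $q_1\in(4\pi/\sA,q_0)$, and let $X_0$ be given by Proposition \ref{prop:flux}.

We first introduce the comparison functions. For $t\ge c$, put
\[
w=\Big(\frac{t-1}{t+1}\Big)^{c/2},\qquad h=\frac{wt}{t^2-1},\qquad z=\frac{2/c-t}{w},\qquad q=\frac{w^2}{t^2-1}.
\]
We regard them as functions of $s=w/c\in[s_0,1/c)$, and a prime denotes $d/ds$. A subscript $0$ refers to $t=c$, which agrees with the definition of $q_0$ in \eqref{eqn:constants}. We also set
\[
G(\zeta,p):=(2-\mu)h_0^2-\mu\zeta^2p^2-2(\mu h_0\zeta+1)p .
\]

\begin{lemma}\label{lem:ode}
The following statements hold:
\begin{enumerate}[(i)]
\item We have $\mu hz-h'>0$ and, for all $p\in\bR$,
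\[
(2-\mu)h^2-(2z'+\mu z^2)p^2-2(\mu hz-h'+1)p=(2-\mu)\frac{t^2}{w^2}(p-q)^2 .
\]
\item We have $z_0\ge0$ and $G(z_0,q_0)=0$.
\item We have $q_0z<h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $t'=(t^2-1)/w$ and $w'=c$, we find
\[
z'=-\frac{t^2-ct+1}{w^2},\qquad h'=qz' .
\]
Using $c^2=2\mu$, we obtain
\[
\mu hz-h'=\frac{(1-\mu)t^2+1}{t^2-1},\qquad-2z'-\mu z^2=(2-\mu)\frac{t^2}{w^2},
\]
which gives (i). Taking $p=q$ in (i) and using $h'=qz'$ gives $G(z_0,q_0)=0$. Also $z_0\ge0$, since $c^2\le2$.

For (iii), we may assume $c\le t\le2/c$. Then $qz/h=\frac{2}{ct}-1\le\frac1\mu-1\le\frac12$. The function $(t+1)^2q=(\frac{t-1}{t+1})^{c-1}$ is increasing and $c\ge2/\sqrt3$, so
\[
\frac{q}{q_0}\ge\Big(\frac{c+1}{2/c+1}\Big)^2>\frac9{16}.
\]
Hence $q_0z/h<\frac89$.
\end{proof}

We now extend $h$ and $z$ below $s_0$. Lemma \ref{lem:ode} gives $G(z_0,q_1)>0$ and $z_0q_1<h_0$. We may therefore fix $\hat z>z_0$ such that
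\begin{equation}\label{eqn:zhat}
G(\hat z,q_1)>0,\qquad(2\hat z-z_0)q_1\le h_0 .
\end{equation}
Next, fix $K$ so large that
\begin{equation}\label{eqn:K}
2Kp^2+G(\hat z,p+q_1)\ge0\quad\text{for all }p\ge0,
\end{equation}
and put $\delta=(\hat z-z_0)/K$. For $s\in[s_0-\delta,s_0]$, define $h=h_0$ and $z=z_0+K(s_0-s)$. Let $\chi:\bR\to[0,1]$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,s_0-\delta]$ and $\chi=0$ on $[s_0,\infty)$. Define $b$ by $b'=z\chi'$ and $b(s_0)=0$. Then $b=0$ for $s\ge s_0$, while
\begin{equation}\label{eqn:b}
z_0\le z\le\hat z,\qquad z_0\chi\le b\le z\chi\qquad\text{on }[s_0-\delta,s_0].
\end{equation}

\begin{proposition}\label{prop:potential}
There is $f\in C^\infty(P)$ such that the vector field $X=\nabla f+\chi(f)X_0$ has the following properties:
\begin{enumerate}[(i)]
\item $\dv X=0$, and $\int_{\Sigma_j}\la X,n\rg=4\pi\delta_{1j}$ for each $j$.
\item $|\la X,n\rg|\le q_1$ on $\p P$, and $\la X,n\rg\ge0$ on $\p P\cap\{f\ge s_0\}$.
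\item After a translation of the coordinates on the end,
\[
f=\frac1c-\frac1r+\frac{\alpha}{4r^2}+O_1(r^{-5/2}).
\]
\item $s_0-\delta\le f<1/c$ on $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $\p P$, put $a_\pm=\frac12(q_1\pm\la X_0,n\rg)\in[0,q_1]$. Given a function $f$, define
\[
E(f)=\lambda_ja_+-\chi(f)a_-\ \text{ on }\Sigma_j,\qquad
\lambda_j=\frac{4\pi\delta_{1j}+\int_{\Sigma_j}\chi(f)a_-}{\int_{\Sigma_j}a_+}.
\]
Since $\int_{\Sigma_j}a_+=4\pi\delta_{1j}+\int_{\Sigma_j}a_-$, we have $\lambda_j\in[0,1]$. We will solve $\dv X=0$ with the boundary condition $\la X,n\rg=E(f)$. This gives (i) and (ii).

Let $\dot H^1$ be the completion, in the norm $\|\nabla v\|_{L^2}$, of the compactly supported smooth functions on $P$, with no condition on $\p P$. Extend $r$ to a smooth function $r\ge1$ on $P$. Given a pair $\tilde v\in L^2(P,e^{-r})\oplus L^2(\p P)$, let $v\in\dot H^1$ solve
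\[
\int_P\big\la\nabla v+\chi(\tfrac1c+\tilde v)X_0,\nabla\varphi\big\rg=-\int_{\p P}E(\tfrac1c+\tilde v)\varphi\qquad\text{for all }\varphi\in\dot H^1 .
\]
As $X_0\in L^2$ and $|E|\le q_1$, these solutions form a bounded subset of $\dot H^1$. Hence $\tilde v\mapsto(v,v|_{\p P})$ is continuous with precompact image, and Schauder's theorem provides a fixed point. Put $f=\frac1c+v$. The data of the equation are bounded, so $f$ is H\"older continuous. Elliptic bootstrapping then shows that $f$ is smooth up to the boundary.

Since $v\in L^6$ and $X_0\to0$ at infinity, local estimates show that $v\to0$ at infinity. Thus $\chi(f)=0$ and $f$ is harmonic outside a compact set. Its flux at infinity is $4\pi$. The usual expansion of harmonic functions gives the formula in (iii), up to a term $\la d,x\rg r^{-3}$. A translation removes this term and preserves the assumed expansions of $g$ and $\psi$.

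For (iv), let $\rho$ be large and put $s_1=\max_{\{r=\rho\}}f\in(s_0,1/c)$. For $\varphi=(f-s_1)_+$, property (ii) gives
\[
\int_{P_\rho}|\nabla\varphi|^2=\int_{P_\rho}\la X,\nabla\varphi\rg=-\int_{\p P}\varphi\la X,n\rg\le0 .
\]
So $f\le s_1$ on $P_\rho$. Next, let $\varphi=(s_0-\delta-f)_+$. On its support, $X-X_0=\nabla f$, and $\la X-X_0,n\rg=(\lambda_j-1)a_+\le0$ along $\Sigma_j$. Hence
\[
\int_P|\nabla\varphi|^2=-\int_P\la X-X_0,\nabla\varphi\rg=\int_{\p P}\varphi\la X-X_0,n\rg\le0,
\]
and $f\ge s_0-\delta$.
\end{proof}

From now on, $h$, $z$, $b$ and $\chi$ are evaluated at $f$. Define
\[
Z=z\nabla f+bX_0 .
\]
Since $\Delta f=-\chi'\la\nabla f,X_0\rg$ and $b'=z\chi'$, we have
\begin{equation}\label{eqn:divZ}
\dv Z=z'|\nabla f|^2\quad\text{almost everywhere}.
\end{equation}

\begin{lemma}\label{lem:interior}
We have $Q(h,Z)\ge2|X|$ almost everywhere in $P$, and $\la Z,n\rg\le h$ on $\p P$.
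\end{lemma}

\begin{proof}
Put $p=|\nabla f|$. Where $f\ge s_0$, we have $X=\nabla f$ and $Z=zX$. By \eqref{eqn:divZ}, $Q(h,Z)-2|X|$ is the left side of the identity in Lemma \ref{lem:ode}(i), so it is nonnegative. At boundary points of this region, $0\le\la X,n\rg\le q_0$, and Lemma \ref{lem:ode}(iii) gives $\la Z,n\rg\le h$.

Where $f<s_0$, we have $h=h_0$ and $|X|\le p+q_1$, while $|Z|\le\hat z(p+q_1)$ by \eqref{eqn:b}. Thus \eqref{eqn:divZ} and \eqref{eqn:K} give
\[
Q(h,Z)-2|X|\ge2Kp^2+G(\hat z,p+q_1)\ge0 .
\]
At boundary points of this region, \eqref{eqn:b} and \eqref{eqn:zhat} give
\[
\la Z,n\rg=z\la X,n\rg+(b-z\chi)\la X_0,n\rg\le\hat zq_1+(\hat z-z_0)q_1\le h_0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:outer}
On large coordinate spheres, with $\eta$ pointing toward infinity,
\[
H+\p_\eta\psi+\la Z,\eta\rg-h=\Big(\frac2c-\alpha-\beta\Big)\frac1{r^2}+O(r^{-5/2}).
\]
\end{lemma}

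\begin{proof}
We have $s=\frac1c-\frac1t+\frac{c}{2t^2}+O(t^{-3})$. By Proposition \ref{prop:potential}(iii), the value $s=f$ corresponds to
\[
t=r+\frac\alpha4-\frac c2+O(r^{-1/2}),\qquad w=1-\frac cr+O(r^{-2}).
\]
Also, $\p_\eta f=r^{-2}-\alpha r^{-3}+O(r^{-7/2})$. Up to errors $O(r^{-5/2})$, we obtain
\begin{align*}
h&=\frac1r-\Big(\frac\alpha4+\frac c2\Big)\frac1{r^2},\\
\la Z,\eta\rg&=-\frac1r+\Big(\frac{3\alpha}4-\frac c2+\frac2c\Big)\frac1{r^2},\\
H+\p_\eta\psi&=\frac2r-\frac{2\alpha+\beta}{r^2}.
\end{align*}
The lemma follows.
\end{proof}

We apply Proposition \ref{prop:band} to $V=P_\rho$ for large $\rho$, with $\p_-V=\p P$ and $\p_+V=\{r=\rho\}$. By Lemma \ref{lem:cut} and Proposition \ref{prop:potential}(i), all fluxes of $X$ lie in $4\pi\bZ$, and the flux through $\p_+V$ is $4\pi$. Lemma \ref{lem:interior} gives properties (i) and (ii) of Proposition \ref{prop:band}. Lemma \ref{lem:outer} and \eqref{eqn:contrary} give property (iii). This contradiction proves Theorem \ref{thm:weighted}.

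\section{Proof of the Inequality in Theorem \ref{thm:main}}\label{sec:slicing}
In this section, we remove the torus directions one at a time without increasing the mass. The argument combines the strongly stable hypersurfaces of Schoen and Yau (see \cite{Schoen}) with torical symmetrization \cite{GL}, in the free boundary form used by Brendle--Hung \cite{BH} and Wang \cite{Wang}.

We always extend $r$ to a smooth function $r\ge1$, and define $\dot H^1$ as in Section \ref{sec:weighted}. On each manifold below, the Hardy and Sobolev inequalities of $\bR^3$ and the Poincar\'e inequality on a compact set give
\begin{equation}\label{eqn:hardy}
\int r^{-2}v^2+\sup_o\int_{B_1(o)}v^2\le C\int|\nabla v|^2,\qquad v\in\dot H^1 .
\end{equation}

Let $0\le j\le k$. We call $(N^{3+j},g,\psi)$ \emph{admissible} if it has the following properties:
\begin{enumerate}[(i)]
\item $N$ is connected and orientable. The complement of a compact set is $(\bR^3\setminus B)\times T^j$ for a flat torus $T^j$, and the projection to $T^j$ extends to $N$.
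\item Near infinity $g=U^2g_0$, where $U$ and $\psi$ depend only on $x\in\bR^3$ and
\[
U^2=1+\frac\alpha r+O_\infty(r^{-3/2}),\qquad\psi=\frac\beta r+O_\infty(r^{-3/2}).
\]
\item $\inf_Nr^4S_{k-j}(g,\psi)>0$, and $H+\p_\eta\psi\ge0$ on $\p N$.
\end{enumerate}
For $j=k$, we require $\psi=0$ and put $S_0=R_g$. The mass of an admissible triple is defined to be
\[
m(N,g,\psi)=\frac{(j+2)\alpha+2\beta}{4}.
\]
This is the mass in Theorem \ref{thm:main} when $j=k$, and the mass in Theorem \ref{thm:weighted} when $j=0$.

The first step is the density argument of Schoen and Yau \cite{SY}; compare \cite{CLSZ}.

\begin{lemma}\label{lem:density}
Let $(M,g)$ be as in Theorem \ref{thm:main}, and let $\ve>0$. There is a metric $\tilde g\ge(1-\ve)g$ such that $(M,\tilde g,0)$ is admissible and has mass at most $m+\ve$.
\end{lemma}

\begin{proof}
Let $\zeta_\rho$ be a rescaled radial cutoff, equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$. Put $g_\rho=\zeta_\rho g+(1-\zeta_\rho)g_0$ and $F_\rho=R_{g_\rho}-\zeta_\rho R_g$. Then $F_\rho=O(\rho^{-2-\tau})$ is supported in $\{\rho\le r\le2\rho\}$. The linear part of the scalar curvature is the divergence of the mass integrand, and $R_g\in L^1$. Hence $\int F_\rho\to-16\pi|T^k|m$ as $\rho\to\infty$.

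Let $a=\frac{4(k+2)}{k+1}$. By \eqref{eqn:hardy}, for large $\rho$ we can solve
\[
-a\Delta_{g_\rho}u+F_\rho u=\rho^{-1}r^{-4},\qquad\p_\eta u=0,\qquad u-1\in\dot H^1,
\]
with $\|\nabla u\|_{L^2}\le C(\rho^{1/2-\tau}+\rho^{-1})$. By \eqref{eqn:hardy} and local estimates, $u\to1$ uniformly and $\int F_\rho(u-1)\to0$.

The metric $u^{4/(k+1)}g_\rho$ satisfies (iii). Separation of variables on the flat end shows that $u=1+A_\rho/r+O_\infty(r^{-2})$, and that $u$ differs from its torus average by an exponentially decaying function. The mass of this metric is $aA_\rho/4$. Integrating the equation gives $4\pi|T^k|aA_\rho=-\int F_\rho u+o(1)$, so the mass tends to $m$. Finally, we use a cutoff to replace $u$ by its torus average very far out. This achieves (ii) and preserves (iii).
\end{proof}

\begin{proposition}\label{prop:slicing}
Let $(N^{3+j},g,\psi)$ be admissible with $1\le j\le4$, and let $\ve>0$. There are a hypersurface $N'\subset N$, a metric $g'\ge(1-\ve)g|_{N'}$, and a function $\psi'$ such that:
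\begin{itemize}
\item $(N',g',\psi')$ is admissible, and $m(N',g',\psi')\le m(N,g,\psi)$.
\item The large two-spheres of $N'$ are homologous in $N$ to those of $N$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the hypersurface.} Let $\theta:N\to\bR/\bZ$ be smooth and equal to the last linear coordinate of $T^j$ on $\{r\ge r_1\}$, where $r_1$ is so large that (ii) holds there. The fibers of this coordinate are parallel flat tori $T^{j-1}$. Let $\p_y$ be the $g_0$-unit field on $T^j$ normal to them. Its flow preserves $g$ and $\psi$ on $\{r\ge r_1\}$.

For large $\rho$, consider integral currents in $\{r\le\rho\}$ whose boundary, modulo $\p N$, is $\{r=\rho,\ \theta=\theta_0\}$ for some $\theta_0$. Let $\Gamma_\rho$ minimize the weighted area $\int e^\psi$ among all these currents and all $\theta_0$.

For almost every $x$ with $r_1<|x|<\rho$, the slice of $\Gamma_\rho$ by $\{x\}\times T^j$ is homologous to $T^{j-1}$. Let $\nu$ be the unit normal and put $e=\p_y/U$. It follows that the integral of $\la\nu,e\rg e^\psi$ over $\Gamma_\rho\cap\{r>r_1\}$ equals the weighted area of a level set of $\theta$ in $\{r_1<r<\rho\}$. Comparison with a fixed regular level set of $\theta$ gives
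\begin{equation}\label{eqn:excess}
\int_{\Gamma_\rho\cap\{r\le r_1\}}e^\psi+\int_{\Gamma_\rho\cap\{r>r_1\}}(1-\la\nu,e\rg)e^\psi\le C,
\end{equation}
with $C$ independent of $\rho$. A subsequence converges, as currents and as varifolds, to a locally minimizing current $\Gamma$ that also satisfies \eqref{eqn:excess}. Since $\dim N\le7$, its support is a smooth oriented hypersurface meeting $\p N$ orthogonally \cite{Federer-GMT,Gruter}.

By \eqref{eqn:excess}, every limit of translates of $\Gamma$ along a divergent sequence in $\bR^3$ is a positive sum of parallel copies of $\bR^3\times T^{j-1}$. The homology class of the slices shows that the total multiplicity is one. By Allard's theorem, the convergence is smooth. Thus, outside a compact set, $\Gamma$ is a graph $y=v$ over $(\bR^3\setminus B)\times T^{j-1}$, and all derivatives of $v$ tend to zero. In the flat metric,
\[
\dv\bigg(\frac{e^\psi U^{j+2}\nabla v}{\sqrt{1+|\nabla v|^2}}\bigg)=0,\qquad\int|\nabla v|^2<\infty .
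\]
Lemma \ref{lem:asymptotics} gives $v=v_\infty+O_\infty(r^{-1})$, with exponentially decaying torus derivatives. Let $N'$ be the noncompact component of $\Gamma$. The remaining torus coordinates of $N$ restrict to a map $N'\to T^{j-1}$ that is homotopic to the projection on the end. So $N'$ satisfies (i), and the assertion about large spheres holds.

\emph{Step 2: the weight.} Let $A$ denote the second fundamental form. On $N'$, consider the operators
\begin{align*}
\mathcal Lu&=-\Delta u-\la\nabla\psi,\nabla u\rg-\big(\ric_N(\nu,\nu)+|A_{N'}|^2-D^2_N\psi(\nu,\nu)\big)u,\\
\mathcal Bu&=\p_\eta u-A_{\p N}(\nu,\nu)u .
\end{align*}
The function $u_0=\la\p_y,\nu\rg=U(1+|\nabla v|^2)^{-1/2}$ satisfies $\mathcal Lu_0=0$ near infinity. We claim that
\begin{equation}\label{eqn:stability}
\mathcal E(u):=\int_{N'}u\,\mathcal Lu\,e^\psi+\int_{\p N'}u\,\mathcal Bu\,e^\psi\ge0
\end{equation}
whenever $u=\lambda u_0$ near infinity for some constant $\lambda$.

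To see this, choose a vector field $Y$ on $N$ with $\la Y,\nu\rg=u$ on $N'$. We take $Y$ to be tangent to $\p N$, equal to $\lambda\p_y$ near infinity, and zero near the other components of $\Gamma$. Its flow carries $\Gamma_\rho$ to competitors, because we also minimized over $\theta_0$. The second variation of $\Gamma_\rho$ along $Y$ is therefore nonnegative. It is an integral over a fixed compact set, so it passes to the limit. In the first variation formula for a large compact piece of $N'$, the term on the outer edge is constant along the flow. Differentiating the other terms identifies the limit with $\mathcal E(u)$. This proves \eqref{eqn:stability}.

Choose $\kappa\in C^\infty_c(N')$ with $\kappa\not\equiv0$ and $0\le2\kappa<S_{k-j}(g,\psi)$. Put $\mathcal E_\kappa(u)=\mathcal E(u)+\int\kappa u^2e^\psi$. The potential of $\mathcal L$ is $O(r^{-3})$. By \eqref{eqn:hardy}, $\mathcal E_\kappa$ extends to $\dot H^1$ as a compact perturbation of the Dirichlet form. It is nonnegative, and it has no kernel by unique continuation. Hence it is coercive.

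Let $u_1$ be a smooth function equal to $u_0$ near infinity. We can solve
\[
(\mathcal L+\kappa)u=0,\qquad\mathcal Bu=0,\qquad u-u_1\in\dot H^1 .
\]
Near infinity, $\dv_{N'}(u_0^2e^\psi\nabla(u/u_0))=0$. By Lemma \ref{lem:asymptotics}, there is a constant $\omega$ with
\[
u/u_0=1+\omega/r+O_\infty(r^{-3/2}),
\]
and the torus derivatives of $u$ decay exponentially. The negative part of $u$ has compact support, so it vanishes by coercivity. The maximum principle and the Hopf lemma give $u>0$.

Approximate $u-u_1$ in $\dot H^1$ by compactly supported functions $v_i$. Using \eqref{eqn:stability}, the equation for $u$, and Green's formula, we obtain
\begin{align*}
0\le\lim_{i\to\infty}\mathcal E_\kappa(u_1+v_i)
&=\int_{N'}u(\mathcal L+\kappa)u_1\,e^\psi+\int_{\p N'}u\,\mathcal Bu_1\,e^\psi\\
&=\lim_{\rho\to\infty}\int_{N'\cap\{r=\rho\}}(u_0\p_\eta u-u\p_\eta u_0)e^\psi=-4\pi|T^{j-1}|\omega .
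\end{align*}
Here $|T^0|=1$. Thus $\omega\le0$.

\emph{Step 3: curvature and mass.} Put $\psi'=\psi+\log u$. We use the following consequences of the Gauss equation and of $\mathcal Bu=0$, valid on a weighted minimal hypersurface with free boundary (see \cite[Section 4]{BH} and \cite[Section 2]{Wang}):
\begin{gather*}
S_\infty(g|_{N'},\psi')=S_\infty(g,\psi)+|\nabla\log u|^2+|A_{N'}|^2+2u^{-1}\mathcal Lu,\\
H_{\p N'}+\p_\eta\psi'=H_{\p N}+\p_\eta\psi .
\end{gather*}
Let $\ell=k-j$. We have $\frac1{\ell+1}|\nabla\psi'|^2\le\frac1\ell|\nabla\psi|^2+|\nabla\log u|^2$, where the first term on the right is absent if $\ell=0$. Hence
\[
S_{\ell+1}(g|_{N'},\psi')\ge S_\ell(g,\psi)-2\kappa,
\]
and (iii) holds.

Near infinity, the induced metric is $U^2(g_0+dv^2)$, where $dv^2=O_\infty(r^{-4})$. On an annulus $\{\rho\le r\le2\rho\}$, we cut off $dv^2$ and interpolate between $\psi'$ and its torus average. This changes $S_{\ell+1}$ by $O(r^{-6})$ on $\{r\ge\rho\}$. For large $\rho$, we obtain an admissible triple with $g'\ge(1-\ve)g|_{N'}$. Its coefficients are $\alpha'=\alpha$ and $\beta'=\beta+\frac\alpha2+\omega$. Its mass is therefore $m(N,g,\psi)+\frac\omega2\le m(N,g,\psi)$.
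\end{proof}

We now apply Lemma \ref{lem:density} once and Proposition \ref{prop:slicing} $k$ times. The result is a three-dimensional submanifold $P\subset M$, with a metric $g_P\ge(1-\ve)^{k+1}g|_P$ and a weight $\psi$. These satisfy the hypotheses of Theorem \ref{thm:weighted} for the form $\Omega|_P$. Consequently,
\[
m+\ve\ge C_k\sqrt{\frac{\sA(P,g_P)}{16\pi}}\ge C_k\sqrt{\frac{(1-\ve)^{k+1}\sA(M,g)}{16\pi}} .
\]
Letting $\ve\to0$ proves the inequality.

\section{Optimality of the Constant in Theorem \ref{thm:main}}\label{sec:sharp}
In this section, we construct scalar-flat metrics that approach equality. They have the form
\begin{equation}\label{eqn:warped}
ds^2+\varrho(s)^2g_{S^2}+e^{2\psi(s)/k}g_{T^k}.
\end{equation}
Such a metric is scalar-flat if and only if
\begin{equation}\label{eqn:riccati}
2\psi''+\frac{4\varrho'}{\varrho}\psi'+\Big(1+\frac1k\Big)(\psi')^2=\frac{2(1-(\varrho')^2)}{\varrho^2}-\frac{4\varrho''}{\varrho}.
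\end{equation}

Fix $\lambda\in(0,1)$. Put $\kappa=\frac{\lambda k}{k+1}$, and define $c_\lambda>1$ by
\[
2(1-c_\lambda^{-2})=\kappa(2-\lambda).
\]
Then $c_\lambda\to c$ as $\lambda\to1$. For $t\ge c_\lambda$, let
\[
w=\Big(\frac{t-1}{t+1}\Big)^{c_\lambda/2},\qquad g_\lambda=w^{-2}\big(dt^2+(t^2-1)g_{S^2}\big),\qquad\psi=\kappa\log w .
\]
A direct computation in the metric $g_\lambda$ gives
\[
\Delta w=0,\qquad|\nabla\log w|^2=\frac{c_\lambda^2w^2}{(t^2-1)^2},\qquad R_{g_\lambda}=\frac{2(1-c_\lambda^2)w^2}{(t^2-1)^2}.
\]
Therefore $S_k(g_\lambda,\psi)=R_{g_\lambda}+\kappa(2-\lambda)|\nabla\log w|^2=0$. The substitution $t=r+\frac1{4r}$ shows that $g_\lambda+e^{2\psi/k}g_{T^k}$ is asymptotic to $\bR^3\times T^k$, with mass
\[
m_\lambda=c_\lambda\Big(1-\frac\kappa2\Big)\longrightarrow\frac1c\qquad\text{as }\lambda\to1 .
\]

Write this metric in the form \eqref{eqn:warped}, with $s=0$ at $t=c_\lambda$. The radius $\varrho=\sqrt{t^2-1}/w$ is increasing, and $\varrho'(0)=0$. Its minimum $\varrho_\lambda=\varrho(0)$ tends to $q_0^{-1/2}$ as $\lambda\to1$. Moreover,
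\[
\psi'(0)=A\sqrt{\frac{\lambda}{2-\lambda}}<A,\qquad\text{where }A=\frac1{\varrho_\lambda}\sqrt{\frac{2k}{k+1}} .
\]
Extend $\varrho$ by the constant $\varrho_\lambda$ for $s\le0$. The solution of \eqref{eqn:riccati} then continues as
\[
\psi'=A\tanh\Big(\frac{(k+1)A}{2k}(s-s_\lambda)\Big)
\]
for some $s_\lambda<0$.

The extended function $\varrho$ is $C^{1,1}$. Approximate it in $W^{2,2}$ by smooth functions that agree with it outside a small neighborhood of $s=0$. For each of them, solve \eqref{eqn:riccati} backward from $s=1$. The resulting functions $\psi'$ converge uniformly on $[s_\lambda-1,1]$, so each of them eventually has a zero near $s_\lambda$. Cutting there gives a smooth scalar-flat metric on a copy of $[0,\infty)\times S^2\times T^k$, with totally geodesic boundary and mass $m_\lambda$.

Let $\Omega$ be the pullback of the area form of $S^2$. A surface with $\int\Omega\ne0$ projects onto $S^2$, so $\sA=4\pi\min\varrho^2$. This is as close to $4\pi\varrho_\lambda^2$ as we wish. As $\lambda\to1$, the ratio $m/\sqrt{\sA/16\pi}$ thus approaches $2\sqrt{q_0}/c=C_k$. This finishes the proof of Theorem \ref{thm:main}.

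\appendix
\section{Asymptotics on Ends with Torus Fibers}\label{sec:asymptotics}
We prove here the expansion used in Proposition \ref{prop:slicing}. All derivatives are taken in the flat metric on $(\bR^3\setminus B)\times T^i$, and exponential decay includes derivatives of every order.

\begin{lemma}\label{lem:asymptotics}
Let $A=(1+a/r)\,\mathrm{Id}+O_\infty(r^{-3/2})$ be a symmetric matrix function whose torus derivatives decay exponentially. Let $v$ have finite Dirichlet energy, and assume that its derivatives of every positive order tend to zero at infinity. Suppose that either $\dv(A\nabla v)=0$, or $A$ is scalar and $\dv(A\nabla v/\sqrt{1+|\nabla v|^2})=0$. Then the torus derivatives of $v$ decay exponentially, and
\[
v=v_\infty+\frac\omega r+O_\infty(r^{-3/2})
\]
for some constants $v_\infty$ and $\omega$.
\end{lemma}

\begin{proof}
Let $\dot v$ be the derivative of $v$ along a parallel field on the torus. It lies in $L^2$ and has mean zero on each torus. It solves a uniformly elliptic linear equation in divergence form whose right side decays exponentially. Put $I(\rho)=\int_{\{r\ge\rho\}}|\nabla\dot v|^2$. The Caccioppoli inequality and the Poincar\'e inequality on the torus give
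\[
I(\rho+1)\le C\big(I(\rho)-I(\rho+1)\big)+Ce^{-\delta\rho}
\]
for some $\delta>0$. Hence $I$ decays exponentially, and so does $\dot v$ by interior estimates.

Let $\bar v$ be the torus average of $v$. It has finite energy and bounded gradient on $\bR^3\setminus B$, so it converges to a constant $v_\infty$. Up to an exponentially decaying error, it satisfies an equation $a^{pq}\p_p\p_q\bar v+b^p\p_p\bar v=0$ with $a^{pq}\to\delta^{pq}$ and $b^p=O(r^{-2})$. The function $r^{-9/10}$ is a strict supersolution near infinity. The maximum principle and rescaled interior estimates give $\bar v-v_\infty=O_\infty(r^{-9/10})$. Returning to the equation, we find $\Delta\bar v=O_\infty(r^{-39/10})$. The expansion follows from the Newtonian potential representation in $\bR^3$.
\end{proof}

\end{document}
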